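# A Maschke theorem for infinite groups, and the conjectures of Burghelea and Talelli in finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any group whose finite subgroups have orders invertible in the coefficient ring. We prove that a submodule of a finitely generated free module over the group ring is a direct summand as soon as there is a non-equivariant projection onto it of finite propagation. We deduce:

- Burghelea's conjecture for groups of finite cohomological dimension whose centralizers are of finite type, with arbitrary Hopf-cyclic coefficients;
- Talelli's conjectures on periodic cohomology and Gorenstein dimension for all groups of type $FP_\infty$;
- quasi-isometry invariance of type $FP$ and of Poincaré duality, integrally for torsion-free groups and rationally for all groups.

## 1. Introduction

### 1.1 The problem

Burghelea [Bu] computed the cyclic homology of a group algebra $kG$ over a field of characteristic zero. Jara and Ştefan [JS, Corollary 5.13] extended this to any modular crossed module $M=\bigoplus_x M_x$, and so to all strongly graded algebras. With $G_x$ the centralizer of $x$, their formula is

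$$
HC_i(kG,M)\cong\bigoplus_{[x],\ \mathrm{ord}\,x<\infty}\ \bigoplus_{j\ge0}H_{i-2j}(G_x/\langle x\rangle,M_x)\ \oplus\bigoplus_{[x],\ \mathrm{ord}\,x=\infty}H_i(G_x/\langle x\rangle,M_x).\tag{1}
$$

Burghelea conjectured that the second sum contributes nothing to the periodic cyclic homology of $kG$ when $G$ has a finite classifying space. This would follow if $G_x/\langle x\rangle$ had finite cohomological dimension over $k$. The Gysin sequence shows only that its cohomology is eventually periodic.

The same gap occurs in several other problems: a group has the symptoms of finite dimension, but finiteness itself has to be assumed. We close this gap for groups of finite type.

### 1.2 Results

Throughout, $k$ is a principal ideal domain, possibly a field. Unmarked tensor products are over $k$ and carry the diagonal action.

A $kG$-module is *projective over finite subgroups* if it is projective over $kH$ for every finite $H\le G$, including $H=1$. The group $G$ *has no $k$-torsion* if the order of every finite subgroup is a unit in $k$. In that case every $k$-free module is projective over finite subgroups. This covers all groups when $k=\mathbb Q$, and torsion-free groups when $k=\mathbb Z$.

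Write free modules as $kG\otimes W$, where $W$ is $k$-free with trivial action. A $k$-linear map $f:kG\otimes W\to kG\otimes W'$ has *propagation $S\subset G$* if
$$f(x\otimes W)\subset k[xS]\otimes W'\quad\text{for all }x\in G.$$
It has *finite propagation* if $S$ can be taken finite. A projective resolution is *$S$-bounded* if it is a direct summand of a nonnegative complex of free modules, of any ranks, all of whose differentials have propagation $S$.

**Theorem A.** Let $S=S^{-1}\ni1$ be a subset of a group $G$ with at most $s$ elements, where $s\ge2$. If a $kG$-module $M$ is projective over finite subgroups and has an $S$-bounded projective resolution, then $\operatorname{pd}_{kG}M<2500\,s^8$.

**Theorem B (Maschke's theorem for infinite groups).** A submodule $N$ of a finitely generated free $kG$-module $F$ is a direct summand if and only if

1. there is a $k$-linear projection of $F$ onto $N$ of finite propagation, and
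2. $N$ is a $kH$-direct summand for every finite $H\le G$.

If $G$ has no $k$-torsion, the first condition suffices.

**Theorem C.** Let $G$ be of type $FP_\infty$ over $\mathbb Z$. Suppose that one of the following holds.

1. $G$ has periodic cohomology after some steps.
2. $G$ has finite Gorenstein cohomological dimension.
3. $G$ has finite asymptotic dimension.
4. $G$ coarsely embeds in a countable group with a finite-dimensional classifying space for proper actions.

Then $G$ has a finite-dimensional classifying space for proper actions. In particular $\operatorname{cd}_{\mathbb Q}G<\infty$, and $\operatorname{cd}_{\mathbb Z}G<\infty$ if $G$ is torsion-free.

**Theorem D.** Let $G$ be a finitely generated group with no $k$-torsion. All finiteness and duality properties below are over $k$.

1. If $G$ is quasi-isometric to a group $H$ of type $FP$, then $G$ is of type $FP$ and $\operatorname{cd}_kG=\operatorname{cd}_kH$. If $H$ is a Poincaré duality group, so is $G$.
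2. If $\operatorname{asdim}G\le d$ and $G$ is of type $FP_{d+1}$, then $\operatorname{cd}_kG\le d$.
3. If $G=E/N$ with $E$ and $N$ of type $FP$, then $G$ is of type $FP$.
4. Let $k=\mathbb Z$ or $\mathbb Q$. If $G$ is the fundamental group of a closed manifold whose universal cover has finitely generated $k$-homology, then $G$ is a Poincaré duality group.

**Theorem E.** Let $k$ be a field of characteristic zero and let $\operatorname{cd}_kG\le n$. If $x\in G$ has infinite order and $G_x$ is of type $FP_{n-1}$ over $k$, then $\operatorname{cd}_k(G_x/\langle x\rangle)\le n-1$.

Suppose that, for each $x$ of infinite order, $G_x$ is a directed union of subgroups of type $FP_{n-1}$ over $k$. Then $G$ satisfies Burghelea's conjecture. Moreover, for every modular crossed module $M$,
$$HP_i(kG,M)\cong\bigoplus_{[x],\ \mathrm{ord}\,x<\infty}\ \bigoplus_{j\equiv i\ (2)}H_j(G_x,M_x).$$
Taking $M_x=A_x/[A_x,A_1]$ computes $HP_*(A/A_1)$ for every strongly $G$-graded algebra $A$.

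We do not remove the finiteness hypotheses. Burghelea's conjecture with unrestricted centralizers, and Talelli's conjectures beyond type $FP_\infty$, are not settled here.

### 1.3 Previous results

**Burghelea's conjecture** was known for particular classes of groups. Eckmann [Ec] treated groups of rational cohomological dimension at most two, and linear groups in characteristic zero of finite rational homological dimension. Ji treated hyperbolic and arithmetic groups. Engel and Marcinkowski [EM], who survey the subject, added mapping class groups, three-manifold groups and others.

**Talelli's conjectures** predict that a torsion-free group with eventually periodic cohomology has finite cohomological dimension, and that finite Gorenstein dimension gives a finite-dimensional classifying space for proper actions [Ta, BDT]. The first was known in Kropholler's hierarchy $\mathbf H\mathfrak F$ [MT], and recently in a larger hierarchy [ET]. Kropholler and Mislin [KM] proved the conclusion of Theorem C for $FP_\infty$ groups in $\mathbf H\mathfrak F$. Theorem C needs no hierarchy.

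**Quasi-isometry invariance** of cohomological dimension was known when both dimensions are assumed finite [Ge, Sa, Li, Ma], and rationally for amenable groups [Sa].

**The inequality $\operatorname{cd}\le\operatorname{asdim}$** was known for groups with finitely dominated classifying space [Dr]. Engel and Marcinkowski [EM] conjecture that finite asymptotic dimension forces finite homological dimension, rationally in general and integrally for torsion-free groups. Theorem D(2) proves both statements in type $FP_\infty$.

**Theorem D(4)** was proved by Stark and Hillman assuming finite virtual cohomological dimension; see [Hi, Theorem 5].

### 1.4 Method and credit

OpenAI's proof of the Bass conjecture [OA, §2] shows that invariant complex-valued cocycles vanish on high-dimensional cycles with connected supports in a graph of bounded degree. We take from it this principle and the Euclidean structures of §3.1. Like [OA], we use the separating filtrations of Papasoglu [Pa] and Alpert [Al], and a coinduced Cantor action [HM, BS].

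The argument of [OA] makes the *expected* size of the last set in the filtration small, so it relies on a positive measure and scalar coefficients. Two changes give an integral statement with module coefficients.

- We construct the filtration by a deterministic local rule, and its last set misses every top-dimensional simplex for *every* parameter. The rule adapts the familiar ball-growing and volume-minus-area arguments.
- Positivity is then unnecessary, and we can average against a *signed, integer-valued* invariant measure.

The ring in §5 plays the role of the ring of bounded functions in Benson's theory of cofibrant modules [Be]. Its use in §6 is related to the methods of [Sa, Ma].

## 2. A parameter space with a signed mean

We shall repeatedly use the following fact. If $M$ is projective over finite subgroups, $H\le G$ is finite, and $L$ is a $k$-free $kH$-module, then
$$(\operatorname{Ind}_H^GL)\otimes M\cong\operatorname{Ind}_H^G(L\otimes M)\quad\text{is projective.}\tag{2}$$

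In this section $G$ is finitely generated, with a left-invariant word metric $d$. For $g\ne1$ put
$$D_g=\mathbb Z/n\ \text{ if $g$ has finite order }n,\qquad D_g=\mathbb Z/2\sqcup\mathbb Z/3\ \text{ otherwise.}$$
Adding $1$ is a permutation of $D_g$ without fixed points. Let $X$ be the space of families $\xi=(\xi_g:G\to D_g)_{g\neq1}$ with
$$\xi_g(xg)=\xi_g(x)+1.$$
It is a product of nonempty finite sets $X_i$, indexed by the pairs $i=(g,x\langle g\rangle)$, and is therefore compact. The group acts by $(h\xi)_g(x)=\xi_g(h^{-1}x)$.

For $L\ge1$, the *$L$-colour* of $a\in G$ is $(\xi_g(a))_{0<d(1,g)\le L}$. There are finitely many $L$-colours, and we fix an order on them. The colour is locally constant in $\xi$ and is unchanged under $(\xi,a)\mapsto(h\xi,ha)$. Distinct elements at distance at most $L$ have different $L$-colours.

Let $\mathcal A$ be the $kG$-module of locally constant functions $X\to k$.

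**Lemma 1.** If $M$ is projective over finite subgroups, the map $M\to\mathcal A\otimes M$, $v\mapsto1\otimes v$, has a $kG$-linear retraction.

*Proof.* Write $\mathcal A=\mathcal A_\infty\otimes\mathcal A_{\rm fin}$, separating the indices $i$ according to the order of $g$.

If $g$ has infinite order, $X_i$ has five elements. Give weight $-1$ to the two with values in $\mathbb Z/2$, and weight $+1$ to the other three. The weights sum to $1$ and are preserved by $G$. Summing a function of finitely many coordinates against the product weights therefore defines a $kG$-linear map $\mathcal A_\infty\to k$ with $1\mapsto1$.

Let $\mathcal F_n\subset\mathcal A_{\rm fin}$ be spanned by the functions of at most $n$ coordinates. Then $\mathcal F_0=k$, and for $n\ge1$,
$$\mathcal F_n/\mathcal F_{n-1}\cong\bigoplus_{|J|=n}\ \bigotimes_{i\in J}(k^{X_i}/k).$$
The summands are $k$-free, and $G$ permutes them. The stabilizer of $J$ is finite, since it preserves a nonempty finite union of finite cosets. By (2), each $(\mathcal F_n/\mathcal F_{n-1})\otimes M$ is projective. Hence $(\mathcal A_{\rm fin}/k)\otimes M$ is projective, and $M\to\mathcal A_{\rm fin}\otimes M$ splits. Combine the two retractions. ∎

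## 3. Compressing the complex of paths

Let $S$ and $s$ be as in Theorem A, and put
$$m=2500s^8,\qquad\beta=2s,\qquad\Lambda=\beta^2\sqrt m.$$
A *path* is a sequence $(x_0,\dots,x_j)$ in $G$ with $x_{i-1}^{-1}x_i\in S$. Let $K$ be the simplicial complex whose simplices are the nonempty subsets of the paths $(x_0,\dots,x_m)$. It is locally finite, has dimension at most $m$, and has finitely many $G$-orbits of simplices.

Let $C$ be the oriented chain complex of the full simplex on $G$, so $C_j=\bigwedge^{j+1}kG$. Let $C(K)\subset C$ be the oriented chain complex of $K$.

**Proposition 2.** If $M$ is projective over finite subgroups, there is a $kG$-chain map $\Theta:C(K)\otimes M\to C\otimes M$ that commutes with the augmentations to $M$ and vanishes in degree $m$.

The complex $C(K)\otimes M$ is induced from the corresponding complex for $\langle S\rangle$. So it suffices to treat $G=\langle S\rangle$, which we assume for the rest of this section. Let $d$ be the word metric of $S$. A ball of radius $r$ has at most $s^r$ elements, so
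$$\sum_{a\in G}\beta^{-d(o,a)}\le2\qquad(o\in G).\tag{3}$$

### 3.1 Volumes

For $a\in G$ and $t=\sum t_xx\in|K|$, put
$$u_a(t)=\sum_xt_x\,d(a,x).$$
These functions are affine on simplices and satisfy $u_a+u_b\ge d(a,b)$. We have $u_a\le m$ on every simplex containing $a$. A simplex that meets $\{u_a\le r\}$ has a vertex within distance $r$ of $a$.

A subset of $|K|$ is *semilinear* if on each closed simplex it is defined by a finite Boolean combination of affine inequalities. Such sets are stable under Boolean operations, closure and locally finite unions. If $Y\neq\emptyset$ is semilinear, then $\dim(\overline Y\setminus Y)<\dim Y$.

Let $\Sigma=\{1\ge y_1\ge\dots\ge y_m\ge0\}\subset\mathbb R^m$, which has volume $1/m!$. A path $\gamma=(x_0,\dots,x_m)$ with distinct entries parametrizes an $m$-simplex by
$$\gamma(y)=x_0+\sum_iy_i(x_i-x_{i-1}),\qquad y\in\Sigma.$$
Every $m$-simplex arises in this way. Define the $G$-invariant measures
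$$\mu_j(Y)=\sum_\gamma\mathcal H^j(\gamma^{-1}Y),$$
where the sum is over all such paths and $\mathcal H^j$ is Euclidean $j$-dimensional Hausdorff measure.

The partial derivatives of $u_a\circ\gamma$ lie in $\{-1,0,1\}$, so its gradient has norm at most $\sqrt m$. Apply the coarea formula for each $\gamma$. For semilinear $Y$ of dimension at most $j$, with $j\ge1$, and Borel $h\ge0$, we obtain
$$\int_{\mathbb R}h(r)\,\mu_{j-1}(Y\cap\{u_a=r\})\,dr\le\sqrt m\int_Yh(u_a)\,d\mu_j.\tag{4}$$

A *rule* is a family $Y=(Y^\xi)_{\xi\in X}$ of semilinear sets such that $Y^{g\xi}=gY^\xi$, and such that $\xi\mapsto Y^\xi\cap\tau$ is locally constant for each closed simplex $\tau$. By compactness, only finitely many sets $Y^\xi\cap\tau$ occur up to translation. Put
$$\|Y\|_j=\sup_{\xi\in X,\ o\in G}\int_{Y^\xi}\beta^{-u_o}\,d\mu_j.$$

At most $(m+1)s^m$ paths $\gamma$ pass through a given vertex. The maximum of $\beta^{-u_o}$ on a simplex is attained at a vertex. Hence (3) gives, for the constant rule $K$,
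$$\|K\|_m\le\frac{2(m+1)s^m}{m!}.\tag{5}$$

### 3.2 One cut

**Lemma 3.** Let $1\le j\le m$ and $\varepsilon>0$. Let $Z$ be a rule of closed sets of dimension at most $j$. Then there are a number $\rho$ and a rule $Z'\subset Z$ of closed sets of dimension at most $j-1$ such that

- each component of $Z^\xi\setminus Z'^\xi$ lies in some set $\{u_a<\rho\}$, and
- $\|Z'\|_{j-1}\le2\Lambda\|Z\|_j+\varepsilon$.

*Proof.* Since $Z$ is a rule, there is a constant $A$ with
$$\mu_j(Z^\xi\cap\{u_a<r\})\le As^r\quad\text{for all }\xi,a,r.$$
Let $\rho>m+1$ be an integer, to be chosen at the end. Put
$$\theta=(s/\beta^2)^\rho,\qquad A'=1+\sqrt m\,(A\beta^{2m+2}+1).$$
Then $\theta\beta^\rho=2^{-\rho}$, and $A'$ does not depend on $\rho$.

*Step 1: choosing one piece.* Fix $\xi$, an element $a$, and a semilinear set $\Omega$ that is open in $Z^\xi$. A *candidate* is a relatively open semilinear subset $U$ of $\Omega\cap\{u_a<\rho\}$. Put
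$$\partial U=\Omega\cap(\overline U\setminus U),\qquad J(U)=\Lambda\mu_j(U)-\mu_{j-1}(\partial U).$$
The supremum $J^*$ of $J$ over all candidates is finite. We claim that some candidate satisfies
$$\overline U\supset\Omega\cap\{u_a\le m\},\qquad J(U)\ge J^*-A'\theta.\tag{6}$$

Choose a candidate $U_0$ with $J(U_0)\ge J^*-\theta$, and let $\Omega_0=\Omega\setminus\overline{U_0}$. For $0<r\le\rho$ put
$$U_r=U_0\cup(\Omega_0\cap\{u_a<r\}),$$
$$v(r)=\mu_j(\Omega_0\cap\{u_a<r\}),\qquad\alpha(r)=\mu_{j-1}(\Omega_0\cap\{u_a=r\}).$$
Each $U_r$ is a candidate, and $\partial U_r\subset\partial U_0\cup(\Omega_0\cap\{u_a=r\})$. Thus
$$J^*\ge J(U_r)\ge J^*-\theta+\Lambda v(r)-\alpha(r).\tag{7}$$

So $\Lambda v(r)\le\alpha(r)+\theta$. Integrating over $(i,i+1)$ and using (4) gives
$$v(i)\le\beta^{-2}\bigl(v(i+1)+\theta\bigr)\qquad(1\le i<\rho).$$
Since $v(\rho)\le As^\rho$, iteration yields $v(m+1)\le(A\beta^{2m+2}+1)\theta$.

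By (4) again, some $r\in(m,m+1)$ has $\alpha(r)\le\sqrt m\,v(m+1)$. By (7), the candidate $U=U_r$ satisfies (6).

*Step 2: a weighted estimate for this piece.* Let $U$ satisfy (6), and let $o\in G$ and $r\in\mathbb R$. The candidate $U'=U\cap\{u_o>r\}$ has
$$\partial U'\subset(\partial U\cap\{u_o\ge r\})\cup(U\cap\{u_o=r\}).$$
Since $J(U')\le J(U)+A'\theta$, we get
$$\mu_{j-1}(\partial U\cap\{u_o<r\})\le\mu_{j-1}(U\cap\{u_o=r\})+\Lambda\mu_j(U\cap\{u_o\le r\})+A'\theta.$$

On $\overline U$ we have $u_o\ge d(o,a)-\rho$. Multiply the last inequality by $(\log\beta)\beta^{-r}$ and integrate over $r>d(o,a)-\rho$. Fubini's theorem, (4), and the inequality $\sqrt m\log\beta\le\Lambda$ give
$$\int_{\partial U}\beta^{-u_o}d\mu_{j-1}\le2\Lambda\int_U\beta^{-u_o}d\mu_j+A'2^{-\rho}\beta^{-d(o,a)}.\tag{8}$$

*Step 3: removing pieces colour by colour.* The candidates, the functional $J$ and condition (6) depend only on $a$ and $\Omega\cap\{u_a\le\rho\}$. For $a=1$, fix a solution of (6) for each possible such set. Transport these choices to every $a$ by left translation.

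Start with $\Omega=Z^\xi$ and go through the $2\rho$-colours in order. For every $a$ of the current colour, take the chosen piece $U_a$. Then replace $\Omega$ by $\Omega\setminus\bigcup_a\overline{U_a}$, where the union is over these $a$.

For elements $a$ of one colour, the sets $\{u_a\le\rho\}$ are pairwise disjoint and locally finite. Hence $\Omega$ remains open and semilinear. On a given simplex, each stage depends on finitely many colours and on the previous stage in finitely many simplices. By induction, each stage is a rule.

After the last colour, $\Omega$ is empty by (6). So $Z^\xi$ is the disjoint union of the open sets $U_a$ and the sets $\partial U_a$, each computed at its own stage. Put
$$Z'^\xi=\bigcup_a\partial U_a=Z^\xi\setminus\bigcup_aU_a.$$
This is a rule of closed sets of dimension at most $j-1$. Each component of $Z^\xi\setminus Z'^\xi$ lies in one $U_a$. Summing (8) over $a$ and using (3) gives
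$$\|Z'\|_{j-1}\le2\Lambda\|Z\|_j+2A'2^{-\rho}.$$
Now take $\rho$ large. ∎

### 3.3 Proof of Proposition 2

We have $2\Lambda\beta s=16s^4\sqrt m=0.32\,m$ and $m!\ge(m/e)^m$. By (5),
$$\beta^m(2\Lambda)^m\|K\|_m\le2(m+1)(0.32e)^m<1.$$
Apply Lemma 3 $m$ times, with small enough $\varepsilon$. We obtain rules
$$|K|=Z_m\supset Z_{m-1}\supset\dots\supset Z_0\supset Z_{-1}=\emptyset,\qquad\|Z_0\|_0<\beta^{-m}.$$
A point of $Z_0^\xi$ in a closed $m$-simplex with vertex $o$ would contribute at least $\beta^{-m}$ to $\|Z_0\|_0$. Therefore **$Z_0^\xi$ misses every closed $m$-simplex, for every $\xi$.**

Call a component of $Z_j^\xi\setminus Z_{j-1}^\xi$ a *stratum of level $j$*. Strata of level $0$ are points. There is an $L$, independent of $\xi$, such that the vertices of the simplices meeting any one stratum form a set of diameter at most $L$. Label the stratum by the unique element of this set with least $L$-colour.

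There are finitely many orbits of compact polyhedra $Z_j^\xi\cap\tau$. Hence $K$ has a $G$-invariant subdivision $K'$ in which all the $Z_j^\xi$ are subcomplexes. To construct it, take the second barycentric subdivision, whose quotient by $G$ is a finite simplicial complex. Subdivide the quotient compatibly with the images of the polyhedra, and lift.

The interior of each simplex of $K'$ lies in a single stratum. Give the simplex the level and label of that stratum. The labels define a simplicial map from the barycentric subdivision of $K'$ to the full simplex on $G$. Composing with subdivision gives an augmentation-preserving chain map
$$T^\xi:C(K)\to C.$$
It satisfies $T^{g\xi}(gc)=gT^\xi(c)$. Since strata are uniformly bounded, $T^\xi(c)$ is locally constant in $\xi$.

An $m$-simplex of the barycentric subdivision is a flag $\tau_0<\dots<\tau_m$ inside an $m$-simplex of $K$. The levels of the $\tau_i$ lie in $\{1,\dots,m\}$, so two of them agree. The union of the interiors of those two simplices is connected, so they lie in the same stratum and have the same label. Hence $T^\xi_m=0$.

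The $T^\xi$ therefore form a $kG$-chain map $T:C(K)\to C\otimes\mathcal A$ with $T_m=0$. Tensor with $M$ and apply the retraction $\mathcal A\otimes M\to M$ of Lemma 1. The result is $\Theta$. ∎

## 4. Proof of Theorem A

Let $P\to M$ be a projective resolution that is a summand of a complex $F$, where $F_j=kG\otimes W_j$ and the differentials have propagation $S$. Let $\epsilon$ be the composite $F_0\to P_0\to M$.

Define $kG$-linear maps $f_j:F_j\to C_j\otimes M$ by
$$f_0(1\otimes w)=[1]\otimes\epsilon(1\otimes w),\qquad f_j(1\otimes w)=[1]\wedge f_{j-1}(\partial(1\otimes w)).$$
Wedging with the vertex $[1]$ contracts the augmented complex $C\otimes M\to M$. So $f$ is a chain map over $\mathrm{id}_M$. By induction, $f_j(x\otimes w)$ is a sum of terms $(x_0\wedge\dots\wedge x_j)\otimes v$ in which $(x_0,\dots,x_j)$ is a path starting at $x$. Thus $f_j$ takes values in $C_j(K)\otimes M$ for $j\le m$.

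Simplices have finite stabilizers, so $C\otimes M$ consists of projective modules by (2). It therefore has a chain map to $P$ over $\mathrm{id}_M$. In degrees at most $m$, the composite
$$P\to F\xrightarrow{f}C(K)\otimes M\xrightarrow{\Theta}C\otimes M\to P$$
is a chain map over $\mathrm{id}_M$, and it is zero in degree $m$.

By the comparison theorem, there are $kG$-linear maps $h_j:P_j\to P_{j+1}$ with $\mathrm{id}_{P_m}=\partial_{m+1}h_m+h_{m-1}\partial_m$. Hence $\partial_m=\partial_mh_{m-1}\partial_m$. So $\operatorname{im}\partial_m$ is a direct summand of $P_{m-1}$, and $\operatorname{pd}M\le m-1$. ∎

We also note that if $V$ is $k$-free and $P$ is an $S$-bounded resolution of $M$, then $P\otimes V$ is an $S$-bounded resolution of $M\otimes V$. Indeed $x\otimes W_j\otimes V=x(1\otimes W_j\otimes V)$.

## 5. The translation ring and Theorem B

Let $R$ be the ring of matrices $(r_{x,y})_{x,y\in G}$ over $k$ for which $\{x^{-1}y:r_{x,y}\ne0\}$ is finite. It acts on the module $k^G$ of all functions $G\to k$. It contains $kG$, acting by $(g\varphi)(x)=\varphi(xg)$. The finitely supported functions form an $R$-submodule that is free of rank one over $kG$. So every free $kG$-module is the restriction of an $R$-module.

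For a $kG$-module $M$, put
$$\widehat M=\{\Psi:G\to M\mid\text{for some finitely generated $k$-submodule $U$, }\Psi(x)\in xU\text{ for all }x\}.$$
This is an $R$-module under $(r\Psi)(x)=\sum_yr_{x,y}\Psi(y)$.

The functor $M\mapsto\widehat M$ is exact, preserves direct sums, and takes nonzero modules to nonzero modules. The map $v\mapsto(x\mapsto xv)$ induces a map $R\otimes_{kG}M\to\widehat M$. This is an isomorphism for $M=kG$, and hence for all $M$. Thus $R$ is faithfully flat over $kG$, and
$$\operatorname{Ext}^i_R(\widehat M,Y)=\operatorname{Ext}^i_{kG}(M,Y)\quad\text{for every $R$-module }Y.\tag{9}$$

Call a $k$-linear map $\varphi:M\to M'$ *controlled* if for each finitely generated $k$-submodule $U\subset M$ there is a finitely generated $k$-submodule $U'\subset M'$ with $\varphi(xU)\subset xU'$ for all $x$. A controlled map need not be equivariant, but it induces an $R$-linear map $\widehat M\to\widehat{M'}$, namely $\Psi\mapsto\varphi\circ\Psi$.

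**Lemma 4.** Let $F=kG\otimes W$ have finite rank, let $N\subset F$ be a submodule, and put $M=F/N$. Suppose there is a $k$-linear projection $q$ of $F$ onto $N$ of finite propagation. If $V$ is a $k$-free $kG$-module and $M\otimes V$ is projective over finite subgroups, then $M\otimes V$ is projective.

*Proof.* Choose a finite $S=S^{-1}\ni1$ such that $q$ has propagation $S$. Each $q_y=yqy^{-1}$ is again a projection onto $N$ of propagation $S$.

Define $F_0=F$ and $F_{j+1}=F_j\otimes kG$, with diagonal action, and put
$$\partial_1(c\otimes y)=q_yc,\qquad\partial_{j+1}(c\otimes y)=c-(\partial_jc)\otimes y\quad(j\ge1,\ y\in G).$$
These maps are equivariant, and $\operatorname{im}\partial_1=N$. We have $\partial_1\partial_2=0$ because $q_y$ fixes $N$, and then $\partial_j\partial_{j+1}=0$ by induction. A cycle $c$ of positive degree equals $\partial(c\otimes1)$. So $F_\bullet$ resolves $M$.

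The module $F_j$ is free on $1\otimes W\otimes(kG)^{\otimes j}$. By induction, each $\partial_j$ changes the first group coordinate only by right multiplication by elements of $S$. Thus the resolution is $S$-bounded. By Theorem A, $n=\operatorname{pd}(M\otimes V)$ is finite.

The map $1-q$ induces a controlled section of $F\to M$, and so of $F\otimes V\to M\otimes V$. Hence $\widehat{M\otimes V}$ is $R$-projective. By (9), $\operatorname{Ext}^i_{kG}(M\otimes V,Y)=0$ for all free $Y$ and all $i>0$.

If $n>0$, the functor $\operatorname{Ext}^n_{kG}(M\otimes V,-)$ is nonzero and right exact, so it cannot vanish on all free modules. Therefore $M\otimes V$ is projective. ∎

*Proof of Theorem B.* An equivariant projection of $F$ has finite propagation, so the conditions are necessary. For sufficiency, take $V=k$ in Lemma 4. If $G$ has no $k$-torsion, the first condition implies the second by averaging over $H$. ∎

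Define $\delta(G)=\operatorname{pd}_Rk^G$.

**Proposition 5.** If $\delta(G)\le d$ and $G$ is of type $FP_d$ over $k$, then every module $V$ that is projective over finite subgroups has $\operatorname{pd}_{kG}V\le d$. If moreover $G$ has no $k$-torsion, then $G$ is of type $FP$ over $k$ and $\operatorname{cd}_kG\le d$.

The hypothesis $FP_d$ holds automatically if $k^G$ is of type $FP$ over $R$.

*Proof.* Take a free resolution $F_\bullet\to k$ that is finitely generated in degrees at most $d$. Let $M=F_d/N$ be its $d$-th syzygy. Since $\widehat k=k^G$, the module $\widehat M$ is projective. So there is an $R$-linear projection $\eta$ of $\widehat{F_d}$ onto $\widehat N$.

The ring $R$ contains the matrix units $E_{x,y}$. Restricting $\eta$ to $E_{1,1}\widehat{F_d}\cong F_d$ gives a $k$-linear projection $q$ onto $N$. Since $\eta$ commutes with $E_{1,x}$, we have $(\eta\Psi)(x)=q(\Psi(x))$. Apply this to $\Psi(x)=xe$, for each $e$ in a finite basis of $F_d$. It follows that $q$ has finite propagation.

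The module $M$ is $k$-free, so $M\otimes V$ is projective over finite subgroups. By Lemma 4 it is projective. It is the $d$-th syzygy of the resolution $F_\bullet\otimes V$, so $\operatorname{pd}V\le d$. Taking $V=k$ gives the second assertion.

For the last assertion, faithful flatness shows that a module $M$ is finitely generated whenever $\widehat M$ is. Apply this, with Schanuel's lemma, to the successive syzygies of $k$. ∎

## 6. Bounds for $\delta(G)$

**Lemma 6.** If there is a $k$-split $kG$-monomorphism $k\to B$ with $\operatorname{pd}B\le d$, then $\delta(G)\le d$.

*Proof.* Every $k$-linear map $B\to k$ is controlled. So $k^G$ is a summand of $\widehat B$, which has projective dimension at most $d$. ∎

**Lemma 7.** Let $P$ be a complex of projective $kG$-modules in degrees $0,\dots,n$. Suppose that each $H_q=H_q(P)$ is finitely generated over $k$, and that $H_h$ has positive rank. Then $\delta(G)\le n-h$. If the $P_i$ are finitely generated, then $k^G$ is of type $FP$ over $R$.

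*Proof.* Since $k$ is a principal ideal domain, there is a $k$-linear chain map $P\to H_*(P)$ inducing the identity on homology, where the target has zero differential. It is controlled, because the target is finitely generated over $k$. By exactness of the hat functor, it induces a quasi-isomorphism of $R$-complexes $\widehat P\to\widehat{H_*(P)}$. Hence, naturally in the $R$-module $Y$,
$$H^i\bigl(\operatorname{Hom}_{kG}(P,Y)\bigr)\cong\bigoplus_q\operatorname{Ext}_R^{i-q}(\widehat{H_q},Y).\tag{10}$$

The module $\widehat{H_h}$ consists of all functions $G\to H_h$, so it has $k^G$ as a summand. Thus $\operatorname{Ext}^i_R(k^G,-)=0$ for $i>n-h$. If the $P_i$ are finitely generated, (10) shows that these Ext functors commute with direct limits in all degrees. This implies type $FP_\infty$ [Br, VIII.4.8], and hence type $FP$. ∎

In the next two lemmas we use the following observation. Let $L$ be a finite subgroup acting on $k$ by a sign character. Then the surjection $kG\to\operatorname{Ind}_L^Gk$ has a controlled section, obtained by choosing coset representatives.

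**Lemma 8.** Let $f:G\to H$ be a coarse embedding of countable groups. Suppose that $\operatorname{cd}_kH\le d$, or that $H$ has a $d$-dimensional classifying space for proper actions. Then $\delta(G)\le d$.

If $f$ is a coarse equivalence and $H$ is of type $FP$ over $k$, then $k^G$ is of type $FP$ over $R$.

*Proof.* For a $kH$-module $M$, let $M^f$ consist of the functions $\Psi:G\to M$ such that $\Psi(x)\in f(x)U$ for all $x$, for some finitely generated $k$-submodule $U$. As before, this defines an exact functor to $R$-modules. It preserves direct sums, is functorial for controlled maps, and satisfies $k^f=k^G$.

The module $(kH)^f$ consists of the $G\times H$ matrices on whose support $d(f(x),y)$ is bounded. Enumerate $H=\{h_1,h_2,\dots\}$, and partition $H$ into the sets
$$Y_i=f(G)h_i\setminus\bigcup_{j<i}f(G)h_j.$$
The nonzero columns of any one matrix lie in finitely many of the $Y_i$.

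For $y\in Y_i$ choose $x_y\in G$ with $y=f(x_y)h_i$. For fixed $i$, the map $y\mapsto x_y$ is injective, and $d(f(x),y)$ is bounded exactly when $d(x,x_y)$ is bounded. Reindexing columns therefore gives
$$(kH)^f\cong\bigoplus_iRe_i,$$
where $e_i$ is the diagonal idempotent of the set $\{x_y:y\in Y_i\}$.

So $(kH)^f$ is projective. By the observation above, so is $k[H/L]^f$ for finite $L$. Apply the functor to a projective resolution of length $d$, or to the cellular chain complex of the classifying space. This gives $\delta(G)\le d$.

If $f$ is a coarse equivalence, only finitely many $Y_i$ are nonempty. The functor then preserves finitely generated projectives. ∎

**Lemma 9.** If $\operatorname{asdim}G\le d$ and $G$ is of type $FP_{d+1}$ over $k$, then $\delta(G)\le d$.

*Proof.* By the observation above, $\widehat C$ is an $R$-projective resolution of $k^G$. Let $Y$ be a right $R$-module, and let $z$ be a cycle of degree $j>d$ in $Y\otimes_R\widehat C=Y\otimes_{kG}C$. The simplices occurring in $z$ have diameter at most some $r$.

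Partition $G$ into uniformly bounded sets so that each $r$-ball meets at most $d+1$ of them. Collapse each set to one of its points. This induces a controlled, augmentation-preserving chain map $C\to C$ that kills all $j$-simplices of diameter at most $r$.

The induced endomorphism of $\widehat C$ is $R$-homotopic to the identity, so $z$ is a boundary. Hence $k^G$ has flat dimension at most $d$. Its $d$-th syzygy can be chosen finitely presented, and a finitely presented flat module is projective. ∎

## 7. Proofs of Theorems C, D and E

### Proof of Theorem C

Take $k=\mathbb Z$. We first show that there is a $d$ with the following property:

> $(*)$ Every $\mathbb ZG$-module $V$ that is projective over finite subgroups has $\operatorname{pd}V\le d$.

In case (2), [BDT, Theorem 2.7] gives a $\mathbb Z$-split embedding of $\mathbb Z$ in a $\mathbb ZG$-module of finite projective dimension. So in cases (2), (3) and (4), property $(*)$ follows from Proposition 5 and Lemmas 6, 9 and 8 respectively.

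In case (1), the functors $H^i(G,-)$ and $H^{i+q}(G,-)$ are naturally isomorphic for some $i\ge2$ and $q\ge1$. Take a resolution of $\mathbb Z$ by finitely generated projectives, with syzygies $M_j$. Then
$$\operatorname{Ext}^1(M_{i-1},-)\cong\operatorname{Ext}^1(M_{i+q-1},-).$$
By the Hilton–Rees theorem [HR], these two syzygies are isomorphic modulo projectives. Being finitely generated, they become isomorphic after adding finitely generated projectives.

Add the corresponding elementary contractible complexes to the resolution, and splice. We obtain an eventually periodic resolution of $\mathbb Z$ by finitely generated projectives. Add complementary projectives, with zero differentials, to make its terms free. Only finitely many matrices occur, so the resolution is $S$-bounded for some finite $S$. Tensoring with $V$ and applying Theorem A gives $(*)$.

The trivial module $\mathbb Q$ has projective dimension at most one over the integral group ring of each finite subgroup. Applying $(*)$ to its first syzygy gives $\operatorname{pd}_{\mathbb ZG}\mathbb Q\le d+1$, and hence $\operatorname{cd}_{\mathbb Q}G<\infty$.

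A group of type $FP_\infty$ with finite rational cohomological dimension has a bound on the orders of its finite subgroups [Kr]. Finally, $(*)$ together with such a bound gives a finite-dimensional classifying space for proper actions [Lü, Theorem 1.10]; see also [KM]. ∎

### Proof of Theorem D

(1) Lemma 8 and Proposition 5 show that $G$ is of type $FP$ and that $\operatorname{cd}_kG\le\operatorname{cd}_kH$. The group $H$ has no $k$-torsion, since $\operatorname{cd}_kH<\infty$. So the reverse inequality follows by symmetry.

The graded $k$-module $H^*(G,kG)$ is a quasi-isometry invariant [Ge, Li]. A group of type $FP$ is a Poincaré duality group exactly when this module is $k$ in one degree and zero in the others.

(2) Combine Lemma 9 with Proposition 5.

(3) Take the $N$-coinvariants of a finite resolution of $k$ by finitely generated projective $kE$-modules. This is a finite complex of finitely generated projective $kG$-modules. Its homology $H_*(N,k)$ is finitely generated over $k$. Apply Lemma 7 with $h=0$, and then Proposition 5.

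(4) Let $Q$ be the manifold and $n$ its dimension. It has the homotopy type of a finite complex. Lemma 7 and Proposition 5, applied to the chain complex of the universal cover, show that $G$ is of type $FP$ over $k$.

For $k=\mathbb Z$, the group $G$ now has finite cohomological dimension. By [Hi, Theorem 5] it is virtually a Poincaré duality group. Being torsion-free, it is a Poincaré duality group.

For $k=\mathbb Q$, put $b_q=\dim H_q(\widetilde Q;\mathbb Q)$. Poincaré duality for $Q$, together with (9) and (10), gives
$$H_{n-i}(\widetilde Q;\mathbb Q)\cong H^i(Q;\mathbb QG)\cong\bigoplus_qH^{i-q}(G,\mathbb QG)^{\oplus b_q}.$$
Summing dimensions over $i$ shows that $H^*(G,\mathbb QG)$ has total dimension one. ∎

### Proof of Theorem E

Let $x$ have infinite order, and let $E\le G_x$ be a subgroup of type $FP_{n-1}$ containing $x$. Since $\langle x\rangle$ is of type $FP_\infty$, the quotient $E/\langle x\rangle$ is of type $FP_{n-1}$ [Bi, Proposition 2.7].

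Take the $\langle x\rangle$-coinvariants of a projective $kE$-resolution of $k$ of length $n$. This complex of projective $k[E/\langle x\rangle]$-modules has homology $k$ in degrees $0$ and $1$, and zero elsewhere. Lemma 7 with $h=1$ and Proposition 5 give
$$\operatorname{cd}_k(E/\langle x\rangle)\le n-1.$$
Taking $E=G_x$ proves the first assertion.

Group homology commutes with directed unions. So under the second hypothesis, the infinite-order terms of (1) vanish for all $i\ge n$. For the group algebra itself, this gives Burghelea's conjecture.

By [JS, Corollary 3.2], $HH_i(kG,M)=H_i(G,M)$, which vanishes for $i>n$. Connes' exact sequence shows that the periodicity map $HC_{i+2}\to HC_i$ is an isomorphism for $i\ge n$. Hence $HP_i\cong HC_i$ in that range.

If $x$ has finite order, then $H_*(G_x/\langle x\rangle,M_x)=H_*(G_x,M_x)$, because $x$ acts trivially on $M_x$ and $k$ has characteristic zero. The stated formula now follows from (1).

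Finally, a strongly graded algebra $A$ is a $kG$-Galois extension of $A_1$. By [JS, Theorem 3.7], its relative cyclic object is that of the modular crossed module $A/[A,A_1]$. ∎
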